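\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\title{Categoricity below $\aleph_\omega$ implies excellence for large atomic classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\def\abar{\bar{a}}
\def\bbar{\bar{b}}
\def\cbar{\bar{c}}
\def\ebar{\bar{e}}
\def\mbar{\bar{m}}
\def\ybar{\bar{y}}
\def\zbar{\bar{z}}
\def\At{{\bf At}}
\def\K{{\bf K}}
\def\A{{\mathfrak A}}
\def\F{{\cal F}}
\def\R{{\mathbb R}}
\def\tp{{\rm tp}}
\def\Aut{{\rm Aut}}
\def\ind{\mathbin{\downarrow}}
\def\bp{\noindent{\bf Proof.}\quad}
\def\ep{\hfill$\Box$\medskip}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Fact}[Theorem]{Fact}

\begin{document}
\maketitle

\begin{abstract}
Suppose that a countable, complete theory has arbitrarily large atomic models. We prove in ZFC that if its class of atomic models is categorical in $\aleph_n$ for every $n\ge 1$, then the class is excellent and is categorical in every uncountable cardinal. Shelah reached this conclusion in 1983 assuming $2^{\aleph_n}<2^{\aleph_{n+1}}$ for all $n$. It follows that categoricity in all uncountable cardinals is absolute.
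\end{abstract}

\section{Introduction}

Shelah's analogue of Morley's theorem \cite{Sh87} says that a sentence of $L_{\omega_1,\omega}$ that is categorical in each of $\aleph_1,\aleph_2,\dots$ is categorical in every uncountable cardinal. The proof assumes that $2^{\aleph_n}<2^{\aleph_{n+1}}$ for all $n$. It uses these inequalities, through the weak diamond, to obtain the amalgamation properties of all finite dimensions that are called {\em excellence}. Whether the cardinal arithmetic can be removed has been asked since then; see \cite[\S 0]{Sh88}. Shelah and Vasey \cite{SV} extend the theory to abstract elementary classes, using cardinal arithmetic or large cardinals, and they leave open whether excellence can be obtained in ZFC.

Work in ZFC has concentrated on the first dimension, which is $\aleph_0$-stability. Laskowski and Shelah \cite{LS} rule out a strong failure of it when there are few models of size $\aleph_1$, and \cite{BLS16,BLS25} give other consequences of that hypothesis. Baldwin, Laskowski and Shelah \cite{BLS24} derive $\aleph_0$-stability from $\aleph_1$-categoricity and a model of size $\beth_1^+$, improving on \cite{Ba12}. In higher dimensions, excellence is known in ZFC for quasiminimal classes \cite{BHHKK}. The recent preprint \cite{OAI} proves eventual categoricity in ZFC, but it starts from categoricity above a large threshold. Here we treat all dimensions, for every sentence with arbitrarily large models.

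Let $T$ be a complete theory in a countable language and let $\At_T$ be its class of atomic models. We call such a class an {\em atomic class}. The structures that are $L_{\infty,\omega}$-equivalent to a given countable structure become an atomic class once we add a predicate for each orbit on finite tuples, and we always regard them in this way. For a subset $A$ of an atomic model, $S(A)$ is the set of complete types $p$ over $A$, in finitely many variables, such that $A\cbar$ is atomic when $\cbar$ realizes $p$. The class is {\em $\aleph_0$-stable} if $S(M)$ is countable for its countable model $M$. It is {\em excellent} if it is $\aleph_0$-stable and, for every $n$, the isolated types are dense over the union of each independent ${\cal P}^-(n)$-system of countable models \cite{Sh87,Ba09}. Our main theorem is:

\begin{Theorem}\label{main}
{\rm (ZFC)} If $\At_T$ has arbitrarily large models, then the following are equivalent:
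\begin{enumerate}
\item $\At_T$ is categorical in $\aleph_n$ for every $1\le n<\omega$;
\item $\At_T$ is categorical in every uncountable cardinal;
\item $\At_T$ is excellent and $\aleph_1$-categorical.
\end{enumerate}
\end{Theorem}

No amalgamation or stability is assumed. Finitely many of the $\aleph_n$ would not suffice, by the examples of Hart and Shelah \cite{HS,BK}. We can also say exactly what categoricity in $\aleph_1,\dots,\aleph_n$ means, using an atomic version of Poizat's {\em belles paires} \cite{Po}.

\begin{Definition}{\em
Let $M\preceq N$ belong to an atomic class $\K$. We say $N$ is {\em rich over $M$} if $N$ realizes every type in $S(M\cbar)$ for every finite $\cbar$ from $N$. The class of such pairs $(N,M)$ is denoted $\K^P$.
}\end{Definition}

If $\K$ is $\aleph_0$-stable, then $\K^P$ is again an atomic class. So we put $\K^{(0)}=\At_T$, and $\K^{(j+1)}=(\K^{(j)})^P$ for as long as $\K^{(j)}$ is $\aleph_0$-stable.

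\begin{Theorem}\label{levels}
{\rm (ZFC)} Suppose $\At_T$ has arbitrarily large models and $n\ge1$. Then $\At_T$ is categorical in $\aleph_1,\dots,\aleph_n$ if and only if it is $\aleph_1$-categorical and $\K^{(0)},\dots,\K^{(n-1)}$ are $\aleph_0$-stable.
\end{Theorem}

Below, {\em absolute} means absolute between transitive models of ZFC that have the same ordinals and contain a real coding $T$.

\begin{Corollary}\label{cor}
{\rm (ZFC)}
\begin{enumerate}
\item For each $n\ge 1$, the statement `$\At_T$ has arbitrarily large models and is categorical in $\aleph_1,\dots,\aleph_n$' is absolute. So is the statement `$\At_T$ is categorical in every uncountable cardinal.'
\item If a sentence of $L_{\omega_1,\omega}$, complete or not, has arbitrarily large models and is categorical in $\aleph_n$ for every $n\ge1$, then it is categorical in every uncountable cardinal.
\end{enumerate}
\end{Corollary}

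Shelah's theorem also produces large models, and it needs only that there are few models in each $\aleph_n$. We do not obtain either of these features in ZFC. In particular, we do not decide whether a sentence with no model of size $\beth_{\omega_1}$ can be categorical in every $\aleph_n$.

As in \cite{Sh87,SV}, the proof trades one dimension of a cube of models for one cardinal. In those papers the weak diamond predicts how an isomorphism acts on the boundary of a cube. We make no predictions. We first prove a weak form of uniqueness, in which most of the boundary is allowed to move, and then show that the whole boundary can be held fixed.

Section~2 collects general tools, including the construction of a chain of models from a failure of stability. Section~3 studies cubes of Ehrenfeucht--Mostowski models, and Proposition~\ref{boundary} there is the passage from the weak form of uniqueness to the strong one. Section~4 obtains the weak form from categoricity and proves the theorems.

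\section{Preliminaries}

In this section $\K$ is any atomic class with an uncountable member, and `model' means member of $\K$. Recall that all countable models are isomorphic and homogeneous, and that every countable atomic set lies in a countable model.

\subsection{Free extensions and rich pairs}

The material on splitting is standard; see \cite{Sh87,Ba09}. A type $p\in S(M)$ is {\em based on} a finite $\mbar$ from $M$ if it does not split over $\mbar$, i.e., if the formulas of $p$ over $\bbar\mbar$ depend only on $\tp(\bbar\mbar)$. This dependence, together with $\tp(\mbar)$, is a {\em scheme} for $p$. Following \cite{BLS24}, $p$ is {\em constrained} if it has a base. In that case, for each $N\succeq M$ the scheme defines the unique extension of $p$ to $S(N)$ that is based in $M$. We call it the {\em free extension} $p|N$.

Write $A\ind_M B$ if, for every finite $\abar$ from $A$, $\tp(\abar/MB)$ does not split over some finite subset of $M$. The following rules are immediate from the definitions.
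\begin{itemize}
\item[(T1)] If $M\preceq M_1\preceq M_2$, $A\ind_M M_1$ and $A\ind_{M_1}M_2$, then $A\ind_M M_2$.
\item[(T2)] If $M\preceq N$, $N\ind_M B$ and $A\ind_N B$, then $AN\ind_M B$.
\end{itemize}

For the rest of this subsection and the next, assume $\K$ is $\aleph_0$-stable. Then every type $p$ over a model $M$ is constrained. Indeed, if $M$ is countable, the stabilizer of $p$ in $\Aut(M)$ is closed and has countable index, so it is open. The general case follows by L\"owenheim--Skolem.

Also, there are only countably many schemes. So a quantifier over $S(M)$ can be replaced by a countable conjunction and a quantifier over bases. Thus richness, $\ind$ and similar notions are expressible in $L_{\omega_1,\omega}$, using predicates for the models involved. An implication between such notions may therefore be checked on countable structures. We refer to this as {\em reflection}.

We say $N$ is {\em rich over a set $A$} if it is rich over some model containing $A$.

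\begin{Lemma}\label{rich}
\begin{enumerate}
\item Let $A\subseteq N$. If $A$ and $S(A)$ are countable, then there is a prime model over $A$, and every type in $S(A)$ extends to $S(N)$. The last assertion also holds for $A=M\cbar$, where $M\preceq N$ has any size and $\cbar$ is finite.
\item If $N$ is rich over $M$, then it is rich over every $M_0\preceq M$. Every countable model has a countable rich extension.
\item Suppose $N,N'$ are countable and are rich over $A,A'$, respectively, and $S(A)$ is countable. Then every elementary bijection $A\to A'$ extends to an isomorphism $N\to N'$.
\end{enumerate}
\end{Lemma}

\bp (1) In each arity $S(A)$ is a countable Polish space, so its isolated points are dense. Every consistent formula over $A$ is realized in $N$, so $S(A)$ is dense in the Stone space. Hence there is a prime model $M_A\preceq N$ over $A$. Given $q\in S(A)$, embed $M_A$ in a model containing $A$ and a realization of $q$. This extends $q$ to $S(M_A)$, and we take the free extension to $N$. The case $A=M\cbar$ follows by reflection.

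(2) A type over $M_0\cbar$ extends to $N$ by (1), and the restriction of this extension to $M\cbar$ is realized. A rich extension is built in $\omega$ steps, using (1).

(3) By the argument for (2), $N$ realizes every type in $S(A\cbar)$ for every finite $\cbar$ from $N$, and likewise for $N'$. Now go back and forth. \ep

So $\K^P$ has a unique countable member, and by reflection it is an atomic class.

\begin{Lemma}\label{pairs}
Let $(N,M),(N',M')\in\K^P$.
\begin{enumerate}
\item Tuples $\cbar$ from $N$ and $\cbar'$ from $N'$ have the same type in $\K^P$ if and only if $\tp(\cbar/M)$ and $\tp(\cbar'/M')$ have a common scheme.
\item If $N\preceq N'$ and $M\preceq M'$, then $(N,M)\preceq(N',M')$ if and only if $N\ind_M M'$.
\end{enumerate}
\end{Lemma}

\bp For (1) we may assume both pairs are countable. If there is a common scheme, take an isomorphism $M\to M'$ matching the bases. It remains elementary when we add $\cbar\mapsto\cbar'$, and by richness it then extends to $N\to N'$. The converse is clear, and (2) follows from (1). \ep

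\subsection{Saturated models}

For uncountable $\mu$, a model is {\em $\mu$-saturated} if it realizes every type over every submodel of size less than $\mu$. By Lemma~\ref{rich}(1), it is then rich over all such submodels. We call $N$ {\em saturated} if it is countable or $|N|$-saturated. Letters $\A,\A'$ denote elementary submodels of a sufficiently large $H(\chi)$ that contain the class, and the other objects under discussion, as elements.

\begin{Lemma}\label{sat}
Suppose $\ind$ is symmetric and $\mu$ is uncountable.
\begin{enumerate}
\item The union of an elementary chain of $\mu$-saturated models is $\mu$-saturated.
\item If $N\in\A$ is $\mu$-saturated and $\mu\subseteq\A$, then $N\cap\A$ is $\mu$-saturated.
\end{enumerate}
\end{Lemma}

\bp For $p\in S(N)$, a {\em $p$-sequence in $N$} consists of tuples $\abar_i$ and an increasing chain of models $M_i\preceq N$, where $p$ is based in $M_0$ and $\abar_i\in M_{i+1}$ realizes the restriction of $p$ to $M_i$. A $\mu$-saturated model contains a $p$-sequence of length $\mu$ for every $p$.

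Let $\bbar$ be a tuple from some $N'\succeq N$. We claim that all but finitely many $\abar_i$ realize the restriction of $p|N'$ to $\bbar$. Suppose $i_0<i_1<\cdots$ are exceptions. The type of $\bbar$ over $\bigcup_k M_{i_k}$ is based in some $M_{i_k}$. So $\bbar\ind_{M_{i_k}}\abar_{i_k}$, and by symmetry $i_k$ is not an exception. It follows that, for any $M\preceq N'$ of size less than $\mu$, some term of a $p$-sequence of length $\mu$ realizes the restriction of $p|N'$ to $M$.

This gives (1), since every type over the union is based in a member of the chain. For (2), let $q\in S(M)$ with $M\preceq N\cap\A$ and $|M|<\mu$. Then $p=q|N$ belongs to $\A$, as its base and scheme do. The largest $\mu^*$ for which $N$ is $\mu^*$-saturated also belongs to $\A$. So $\A$ contains a $p$-sequence of length $\mu^*$. Its first $\mu$ terms lie in $\A$, and one of them realizes $q$. \ep

\subsection{A chain arising from an unconstrained type}

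We no longer assume stability. The next Proposition is a variant of the theorem of \cite{BLS24} that there is an uncountable model in which every limit type is constrained. That theorem is proved by forcing. We use instead Velleman's theorem \cite{Ve} that simplified $(\omega,1)$-morasses exist in ZFC, in the following form (see also \cite{To}).

\begin{Fact}\label{morass}
There are integers $s_k<r_k$ and families $\F_k\subseteq[\omega_1]^{r_k}$, for $k<\omega$, such that:
\begin{enumerate}
\item $\F_0$ is the set of all singletons;
\item each $u\in\F_{k+1}$ is the union of two {\em halves} $u^0,u^1\in\F_k$, where $|u^0\cap u^1|=s_k$ and $u^0\cap u^1<u^0\setminus u^1<u^1\setminus u^0$;
\item any finitely many members of $\bigcup_k\F_k$ can be reached from a single member by repeatedly passing to halves.
\end{enumerate}
\end{Fact}

\begin{Proposition}\label{antichain}
Let $M\preceq M'$ be countable and let $\abar$ be a tuple from $M'$ with $\tp(\abar/M)$ unconstrained. Then there are a continuous elementary chain $\langle M_\delta:\delta<\omega_1\rangle$ and isomorphisms $g_\delta:(M',M)\to(M_{\delta+1},M_\delta)$ such that
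$$\tp(g_\gamma\abar/M_\gamma)\neq\tp(g_\delta\abar/M_\gamma)\quad\hbox{whenever }\gamma<\delta.$$
\end{Proposition}

\bp An {\em $r$-chain} is a chain $N_0\preceq\dots\preceq N_r$ with isomorphisms $f_i:(M',M)\to(N_{i+1},N_i)$ for $i<r$. An {\em $r$-condition} is a finite set of formulas in variables $x_{i,b}$ (for $i<r$ and $b\in M'$) that holds in some $r$-chain under the assignment $x_{i,b}\mapsto f_i(b)$. Let $B_k$ consist of the first $k$ elements of $M'$ in some enumeration. We construct $r_k$-conditions $\pi_k$ satisfying:
\begin{itemize}
\item[(a)] For each $i<r_k$, $\pi_k$ contains a complete formula in $\langle x_{i,b}:b\in B_k\rangle$.
\item[(b)] For $i<l<r_k$ and $b\in B_k$, $\pi_k$ contains an equation $x_{i,b}=x_{l,b'}$ with $b'\in M$. For $0<i<r_k$ and $b\in B_k\cap M$, it contains an equation $x_{i,b}=x_{i-1,b'}$.
\item[(c)] $\pi_{k+1}$ contains $\pi_k$, and also the copy of $\pi_k$ in which each index $l\ge s_k$ is replaced by $l^+=l+r_k-s_k$.
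\item[(d)] For $s_k\le i,l<r_k$, $\pi_{k+1}$ contains $\varphi(x_{i,\abar},x_{i,\bbar})\wedge\neg\varphi(x_{l^+,\abar},x_{i,\bbar})$ for some formula $\varphi$ and some $\bbar$ from $M$.
\end{itemize}

Clauses (a) and (b) are met by adding formulas that hold in a witnessing chain. For (c) and (d), write $r=r_k$ and $s=s_k$, and fix an $r$-chain satisfying $\pi_k$. Let $F\subseteq N_s$ be the set of values of those variables $x_{i,b}$ with $i<s$ that occur in $\pi_k$.

We build an isomorphism $e:N_r\to N_s$, starting with the identity on $F$. Run through the pairs $(i,l)$ in (d), in order of nondecreasing $i$. When we reach $(i,l)$, the map $e$ is defined on a finite $D\subseteq N_i$. As $\tp(f_i\abar/N_i)$ splits over $D$, there are $\ybar,\ybar'$ from $N_i$ with the same type over $D$ and with $\tp(f_i\abar,\ybar)\ne\tp(f_i\abar,\ybar')$. Choose $\zbar$ from $N_s$ realizing $e(\tp(\ybar/D))$. After interchanging $\ybar$ and $\ybar'$ if necessary, $\tp(f_i\abar,\ybar)\ne\tp(f_l\abar,\zbar)$. Put $e(\ybar)=\zbar$. When all pairs have been treated, extend $e$ to an isomorphism.

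Now extend $e^{-1}$ to an isomorphism $h$ of $N_r$ onto an elementary extension of $N_r$, and put $f_{l^+}=h\circ f_l$ for $s\le l<r$. This gives an $r_{k+1}$-chain. It satisfies both copies of $\pi_k$, since $h$ fixes $F$. It also satisfies formulas as in (d), since $h(\zbar)=\ybar$.

For $u\in\F_k$, obtain $\pi_u$ from $\pi_k$ by replacing the index $i$ with the $i$th element of $u$. By (c) and Fact~\ref{morass}(3), the union of all the $\pi_u$ is consistent with the theory of $\K$. Realize it, and let $g_\delta(b)$ be the value of $x_{\delta,b}$. By (a), $g_\delta$ is elementary. Put $M_\delta=g_\delta(M)$. By (b), $M_\delta=\bigcup_{\gamma<\delta}g_\gamma(M')$ for $\delta>0$. So the chain is continuous and $M_{\delta+1}=g_\delta(M')$.

Finally, given $\gamma<\delta$, choose $u\in\F_{k+1}$ containing both, with $k$ least. Then $\gamma\in u^0\setminus u^1$ and $\delta\in u^1\setminus u^0$, so (d) gives the required inequality. \ep

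\section{Cubes of Ehrenfeucht--Mostowski models}

From now on, assume that $\At_T$ has arbitrarily large models. By Morley's omitting types theorem (see \cite{Ke71}), we may fix an Ehrenfeucht--Mostowski template $\Phi$, in a countable Skolem expansion, such that $\Phi(I)\in\At_T$ for every linear order $I$. Here $\Phi(I)$ is the reduct to the language of $T$. Each tuple from $\Phi(I)$ is given by terms in a finite tuple from $I$, which we call a {\em support}.

\subsection{The classes $\K_n$}

An {\em $n$-order} is a linear order $I$ without endpoints, with subsets $I^0,\dots,I^{n-1}$, such that each of the $2^n$ {\em colors} (the atoms of the Boolean algebra that they generate) meets every interval $(a,b)$ with $a<b$. Finite partial isomorphisms between two $n$-orders form a back-and-forth system. In particular, there is a unique countable $n$-order $Q_n$. For an $n$-order $I$ put
$$\Phi_n(I)=(\Phi(I),\Phi(I^0),\dots,\Phi(I^{n-1})),$$
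and call the new predicates $P_0,\dots,P_{n-1}$.

The back-and-forth systems lift to these structures. Thus the $L_{\infty,\omega}$-type of a tuple depends only on its terms and on the quantifier-free type of its support. Also, embeddings of $n$-orders induce $L_{\infty,\omega}$-elementary embeddings.

\begin{Definition}{\em
$\K_n$ is the atomic class of structures that are $L_{\infty,\omega}$-equivalent to $\Phi_n(Q_n)$. Let $C\in\K_n$ and $J\subseteq n$.
\begin{itemize}
\item $C^{-J}\in\K_{n-|J|}$ is the reduct that forgets the $P_i$ with $i\in J$.
\item The {\em sides} of $C$ are the $2n$ structures $C^{-\{i\}}$ and $P_i^C$, for $i<n$. They belong to $\K_{n-1}$, and $P_i^C\preceq C^{-\{i\}}$.
\item $\partial_JC=\bigcup_{i\in J}P_i^C$. An {\em isomorphism} $\partial_JC\to\partial_JC'$ is a bijection that restricts to an isomorphism $P_i^C\to P_i^{C'}$ for each $i\in J$.
\end{itemize}
}\end{Definition}

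Note that $\K_0=\At_T$. Also, $\K_n$ is closed under permuting the predicates, so any one of them may be regarded as the last. Our inductive hypothesis will be:
\begin{quote}
$(*)_n$\quad For every $j<n$, $\K_j$ is $\aleph_0$-stable and $\K_{j+1}=(\K_j)^P$.
\end{quote}

It is convenient to have an ambient order. Let $\R_n$ be the real line, made into an $n$-order in which every color meets every interval in an uncountable set. A subset $I\subseteq\R_n$ is {\em dense} if it meets every color in every interval. If $I$ is countable and dense, then $(\R_n,I)$ is an $(n+1)$-order. Every countable member of $\K_n$ is isomorphic to $\Phi_n(I)$ for such an $I$.

\begin{Lemma}\label{EMind}
Suppose $\K_j$ is $\aleph_0$-stable. Let $I_1,I_2$ and $I_0=I_1\cap I_2$ be sub-$j$-orders of a $j$-order $I$. Then $\Phi_j(I_1)\ind_{\Phi_j(I_0)}\Phi_j(I_2)$.
\end{Lemma}

\bp By reflection, assume $I$ is countable. Let $\cbar$ have support $\bar\alpha\bar\beta$, with $\bar\alpha$ from $I_0$ and $\bar\beta$ disjoint from $I_2$. We may enlarge $I_2$ to $I\setminus\bar\beta$. Let $p=\tp(\cbar/\Phi_j(I_2))$ and let $H$ be its stabilizer in $G=\Aut(I_2)$. Write $G_A$ for the pointwise stabilizer of $A$. Since $p$ has a base, $G_A\subseteq H$ for some finite $A\supseteq\bar\alpha$. Take $A$ minimal.

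Suppose $a\in A\setminus\bar\alpha$. The automorphisms of $I$ that fix $\bar\beta$ and $A\setminus\{a\}$ restrict to members of $H$, and they can move $a$ in either direction. Composing them with members of $G_A$, we can move $a$ to any point with the same type over $A\setminus\{a\}$. Hence $G_{A\setminus\{a\}}\subseteq H$, contrary to minimality.

So $G_{\bar\alpha}\subseteq H$. Some $g\in G_{\bar\alpha}$ moves the support of a base of $p$ into $I_0$, and $p=gp$ is then based in $\Phi_j(I_0)$. \ep

\begin{Lemma}\label{room}
Assume $(*)_n$.
\begin{enumerate}
\item In $\K_j$, for $j<n$, the relation $\ind$ is symmetric.
\item If $C\in\K_n$ is countable and $\emptyset\ne J\subseteq n$, then $C^{-J}$ is rich over $\partial_JC$.
\end{enumerate}
\end{Lemma}

\bp (1) Suppose $\abar\ind_M\bbar$. By reflection we may take $M=\Phi_j(I_0)$, with $I_0\subseteq\R_j$ countable and dense. Choose $I_1,I_2\subseteq\R_j$ meeting in $I_0$, with each $I_l\setminus I_0$ dense. By $(*)_n$, there are $\abar'$ in $\Phi_j(I_1)$ realizing $\tp(\abar/M)$ and $\bbar'$ in $\Phi_j(I_2)$ realizing $\tp(\bbar/M)$. By Lemma~\ref{EMind}, $\abar'\ind_M\bbar'$ and $\bbar'\ind_M\abar'$. The first gives $\tp(\abar'\bbar'/M)=\tp(\abar\bbar/M)$, so the second gives $\bbar\ind_M\abar$.

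(2) Write $C=\Phi_n(I)$. The sets $I^l$ for $l\notin J$, together with $\bigcup_{i\in J}I^i$, make $I$ into an $(n-|J|+1)$-order. So $C^{-J}$ is rich over $\Phi(\bigcup_{i\in J}I^i)$. \ep

The next Proposition shows that only the stability clause of $(*)_n$ will need to be verified.

\begin{Proposition}\label{step}
Suppose $\At_T$ is $\aleph_1$-categorical, $(*)_n$ holds, and $\K_n$ is $\aleph_0$-stable. Then $(*)_{n+1}$ holds.
\end{Proposition}

\bp It suffices to show that $\Phi_n(\R_n)$ is $\aleph_1$-saturated. For then it is rich over $\Phi_n(I)$, where $I$ is countable and dense. This pair lies in both $\K_{n+1}$ and $(\K_n)^P$, so the two classes coincide.

If $n=0$, the union of an $\omega_1$-chain of countable rich extensions is saturated. By categoricity, so is $\Phi(I)$ for every $I\subseteq\R$ of size $\aleph_1$, and we are done. So let $n>0$, and view $\K_n$ as $(\K_{n-1})^P$.

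\medskip\noindent{\bf Claim.} If $(N,M)\preceq\Phi_n(\R_n)$ is countable and $(N',M')$ is a proper elementary extension of it, then there is $a\in N'\setminus N$ whose type over $(N,M)$ is realized in $\Phi_n(\R_n)$.

\medskip\bp Let $R$ be the last predicate of $\R_n$. Within this proof, $\tp$ and $\ind$ refer to $\K_{n-1}$.

First suppose $M'\ne M$. Pick $a\in M'\setminus M$, and note that $a\notin N$. By $(*)_n$, $\Phi_{n-1}(R)$ is rich over its countable submodels, so it contains some $a^*$ realizing $\tp(a/M)$. Let $\ebar$ be from $N$, with $\tp(\ebar/M)$ based on $\mbar$. The types of $\ebar$ over $M'$ and over $\Phi_{n-1}(R)$ are both free extensions of $\tp(\ebar/M)$. So the types of $a\ebar$ and $a^*\ebar$ over these two models have a common scheme, with bases $a\mbar$ and $a^*\mbar$. Now apply Lemma~\ref{pairs}(1).

Next suppose $M'=M$, and pick any $a\in N'\setminus N$. Choose a countable dense $I$ with $N\subseteq\Phi(I)$, and put $I^*=I\cup(\R_n\setminus R)$. Then $\Phi_{n-1}(I^*)$ is rich over $\Phi_{n-1}(I)$, so it contains some $a^*$ realizing the free extension of $\tp(a/N)$ to $\Phi_{n-1}(I)$. The last predicate of $\Phi_n(I^*)$ is $\Phi(I\cap R)$, and $a^*N\ind_M\Phi(I\cap R)$ by (T2). So Lemma~\ref{pairs}(1) applies again. \ep

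Now let $C\preceq\Phi_n(\R_n)$ be countable, and let $C'\succeq C$ be countable. Take a maximal elementary embedding over $C$ of a model $C''$, with $C\preceq C''\preceq C'$, into $\Phi_n(\R_n)$. If $C''\neq C'$, the Claim extends it to $C''a$ for some new $a\in C'$, and hence to a prime model over $C''a$ inside $C'$. So $C''=C'$. Thus every type over $C$ is realized. \ep

\subsection{Holding the boundary fixed}

Hypothesis $(*)_n$ says that a countable cube is unique over any one of its predicates. We now show that it is unique over all of them at once.

\begin{Proposition}\label{boundary}
Assume $(*)_n$. Let $C\in\K_n$ be countable and let $\emptyset\neq J\subseteq n$. Then:
\begin{enumerate}
\item $S(\partial_JC)$, computed in $\K_{n-|J|}$, is countable;
\item every automorphism of $\partial_JC$ extends to an automorphism of $C$.
\end{enumerate}
\end{Proposition}

\bp We argue by induction on $|J|$. For $|J|=1$, use $(*)_n$ and Lemma~\ref{rich}(3). So assume $0,1\in J$, and that both clauses hold for $J_0=J\setminus\{0\}$ and for $J_1=J\setminus\{1\}$. Put $\K'=\K_{n-|J|}$. Types and elementary maps refer to $\K'$ unless we say otherwise.

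Write $C=\Phi_n(I)$ with $I\subseteq\R_n$ countable and dense, and abbreviate $\partial_J\Phi_n(I)$ by $\partial(I)$. Call $Z\subseteq I^0$ {\em removable} if both $Z$ and $I^0\setminus Z$ meet every color of $I^0$ in every interval. The following Claims apply to every countable dense $I$.

\medskip\noindent{\bf Claim 1.} Let $Z$ be removable and put $P=\Phi(I^0\setminus Z)$. Let $\tau$ be an automorphism of $\partial_JC$ that is the identity on $\partial_{J_1}C$. Then some automorphism $h$ of $C^{-J}$ agrees with $\tau$ on $P\cup\partial_{J_0}C$.

\medskip\bp We use two more members of $\K_n$. The {\em outer cube} $C_{\rm out}$ is $C$ with the predicate $P_0$ replaced by $P$. The {\em lower cube} $C_{\rm low}$ has universe $P_0^C$, and its predicates are $P$ and the sets $P_i^C\cap P_0^C$ for $i>0$. Both come from $n$-orders, because $Z$ is removable.

As $\tau$ fixes $P_0^C$ pointwise, it restricts to an automorphism of $\partial_{J_0}C_{\rm out}$. By induction this restriction extends to some $h_0\in\Aut(C_{\rm out})$. Now $h_0$ maps $P$ onto itself and fixes $\partial_{J_0}C_{\rm low}$ pointwise. Hence it maps $\partial_JC_{\rm low}$ onto itself. We must undo its action on $P$.

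By Lemma~\ref{room}(2), $C_{\rm low}^{-J}$ is rich over a model $C^0$ containing $\partial_JC_{\rm low}$. By the same Lemma and Lemma~\ref{rich}(2), $C^{-J}$ is also rich over $C^0$. So there is an isomorphism $e:C_{\rm low}^{-J}\to C^{-J}$ fixing $C^0$ pointwise. Then $e^{-1}h_0e$ agrees with $h_0$ on $\partial_JC_{\rm low}$. It is therefore an automorphism of $C_{\rm low}$ that equals $h_0$ on $P$ and is the identity on $\partial_{J_0}C_{\rm low}$.

Next, $C_{\rm low}$ and $C_{\rm out}$ are rich pairs of members of $\K_{n-1}$, with the same lower model $P$. So they are isomorphic over $P$. Transporting $e^{-1}h_0e$ along such an isomorphism gives $h_1\in\Aut(C_{\rm out})$ that equals $h_0$ on $P$ and is the identity on $\partial_{J_0}C$. Take $h=h_1^{-1}h_0$. \ep

\noindent{\bf Claim 2.} If $Z$ is removable and $q\in S(\partial(I))$, then the restriction of $q$ to $\partial(I\setminus Z)$ is realized in $\Phi_n(\R_n)^{-J}$.

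\medskip\bp Write $W=P_1^C$ and $A=\partial_{J_1}C$, so that $\partial(I)=W\cup A$. Realize $q$ by $\cbar$ in a countable $D\in\K'$ that contains $\partial(I)$ and is rich over $W$. Both $(D,W)$ and $C^{-J_1}$ belong to $\K''=(\K')^P$. By Lemma~\ref{pairs}(1), the identity on $A$ is $\K''$-elementary between them.

Let $(D^+,V)$ be a countable rich extension of $(D,W)$ in $\K''$. Together these form a member of $\K_{n-|J|+2}$, one of whose sides is $(V,W)$. So $V$ is rich over $W$.

Obtain $I^+$ from $I$ by adding countably many new points, densely in just those colors that lie outside all the predicates indexed by $J_1$. Put $C^+=\Phi_n(I^+)$ and $W^+=P_1^{C^+}$. Then $\partial_{J_1}C^+=A$, and $W^+$ is rich over $W$. By induction, there are only countably many $\K''$-types over $A$. So Lemmas~\ref{room}(2) and~\ref{rich}(3) give an isomorphism
$$f:(D^+,V)\to(C^+)^{-J_1}$$
that fixes $A$ pointwise.

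As $W^+=f(V)$ is rich over both $f(W)$ and $W$, it has an automorphism $\tau$ such that $\tau f$ is the identity on $W$. Since $A\cap W^+\subseteq W$, $\tau$ fixes $A\cap W^+$ pointwise. Extending $\tau$ by the identity on $A$, we get an automorphism of $\partial_JC^+$ as in Claim~1. Also, $Z$ is removable in $I^+$, since $(I^+)^0=I^0$. Let $h$ be given by Claim~1 for $I^+$. Then $hf$ is elementary and is the identity on $\partial(I\setminus Z)$. So $hf(\cbar)$ is the required realization. \ep

\noindent{\bf Claim 3.} Every $q\in S(\partial(I))$ is realized in $\Phi_n(\R_n)^{-J}$.

\medskip\bp We extend $q$ to a larger boundary and apply Claim~2 there. Choose pairwise disjoint removable sets $Z_t\subseteq I^0$ for $t<\omega$. By Claim~2, let $\cbar_t$ realize the restriction of $q$ to $\partial(I\setminus Z_t)$, and fix a support for each $\cbar_t$. Choose a countable $Z\subseteq\R_n$, disjoint from $I$ and from all these supports, that is removable in $I'=I\cup Z$.

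Let $\ybar$ be a tuple from $\partial(I')$. Write each entry as a term in points of some $(I')^i$ with $i\in J$, and let $s$ be the finite set of points used. All sufficiently large $t,t'$ satisfy $s\cap(Z_t\cup Z_{t'})=\emptyset$. Given such $t,t'$, move the points of $s\cap Z$ to nearby points of the same colors in $I\setminus(Z_t\cup Z_{t'})$. We can do this without changing their position relative to one another, to the rest of $s$, or to the supports of $\cbar_t$ and $\cbar_{t'}$. This turns $\ybar$ into a tuple $\ybar^*$ from $\partial(I\setminus(Z_t\cup Z_{t'}))$, and
$$\tp(\cbar_t\ybar)=\tp(\cbar_t\ybar^*)=\tp(\cbar_{t'}\ybar^*)=\tp(\cbar_{t'}\ybar).$$

So $\tp(\cbar_t/\ybar)$ is eventually constant for each $\ybar$. The eventual values form a type $q'\in S(\partial(I'))$, and $q'$ extends $q$. By Claim~2, applied to $I'$, $Z$ and $q'$, the type $q$ is realized. \ep

Clause (1) follows. Indeed, $\partial(I)$ lies in the countable model $C^{-J}$, and $\K'$ is $\aleph_0$-stable, so $\Phi_n(\R_n)^{-J}$ realizes only countably many types over $\partial(I)$.

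For (2), let $\sigma$ be an automorphism of $\partial_JC$. By induction, we may compose it with an automorphism of $C$ and assume that it is the identity on $A=\partial_{J_1}C$. We check that $\sigma$ is elementary. Let $\ybar$ be from $P_1^C$ and let $\ebar$ be from $A$. Take supports for $\ybar$ and $\sigma\ybar$ in $I^1$, and for each entry of $\ebar$ take a support in some $I^i$ with $i\in J_1$. Move those support points of $\ebar$ that lie outside $I^1$ to nearby points of $I^1$, keeping the other predicates and all relative positions unchanged. This turns $\ebar$ into a tuple $\ebar^*$ from $A\cap P_1^C$. As $\K'$ does not see the predicate $P_1$,
$$\tp(\ybar\ebar)=\tp(\ybar\ebar^*)=\tp(\sigma\ybar,\ebar^*)=\tp(\sigma\ybar,\ebar).$$
By (1) and Lemmas~\ref{room}(2) and~\ref{rich}(3), $\sigma$ extends to an automorphism of $C^{-J}$. This automorphism preserves each $P_i$ with $i\in J$, because $\sigma$ does. \ep

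\subsection{Uncountable cubes}

We now transfer uniqueness upward, following the pattern of \cite{Sh87}.

\begin{Lemma}\label{hered}
Assume $(*)_n$. Let $N\in\K_j$ be saturated of size $\lambda$. Let $N\in\A\in\A'$, where $\A$ and $\A'$ have size $\mu<\lambda$ and include $\mu$. Suppose $j+1\le n$, and suppose $j+2\le n$ if $\mu$ is uncountable. Then $(N\cap\A',N\cap\A)$ is a saturated member of $\K_{j+1}$.
\end{Lemma}

\bp Put $M=N\cap\A$. Then $(N,M)\in\K_{j+1}$, and our pair is the elementary submodel $(N,M)\cap\A'$. This suffices if $\mu=\aleph_0$. Otherwise, by Lemma~\ref{sat}(2) it is enough to show that $(N,M)$ is $\mu$-saturated.

Let $(N^-,M^-)\preceq(N,M)$ have size less than $\mu$. We know the following:
\begin{itemize}
\item $M$ is rich over $M^-$, by Lemma~\ref{sat}(2);
\item $N^-$ is rich over $M^-$, and $N^-\ind_{M^-}M$;
\item $N$ is rich over $M\cup N^-$, since $\mu<\lambda$.
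\end{itemize}
We show that these imply $(N,M,N^-)\in\K_{j+2}$, which says that $(N,M)$ is rich over $(N^-,M^-)$.

By reflection, assume everything is countable. Let $C\in\K_{j+2}$ be countable and let $J=\{j,j+1\}$. Choose an isomorphism $M^-\to P_j^C\cap P_{j+1}^C$. By richness, it extends to isomorphisms $M\to P_j^C$ and $N^-\to P_{j+1}^C$. Their union is elementary in $\K_j$, by uniqueness of free extensions. By Proposition~\ref{boundary}(1) and Lemmas~\ref{room}(2) and~\ref{rich}(3), it extends to an isomorphism $N\to C^{-J}$. \ep

\begin{Proposition}\label{unique}
Suppose either that $(*)_n$ holds and $\lambda=\aleph_m$ with $j+m\le n$, or that $(*)_n$ holds for all $n$ and $\lambda$ is any infinite cardinal. Let $N,N'\in\K_j$ be saturated of size $\lambda$, and let $J\subseteq j$. Then every isomorphism $g:\partial_JN\to\partial_JN'$ extends to an isomorphism $N\to N'$. In particular, taking $J=\emptyset$, $N\cong N'$.
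\end{Proposition}

\bp We argue by induction on $\lambda$, for all $j$ and $J$. The countable case follows from Proposition~\ref{boundary}(2) and the uniqueness of the countable model.

For uncountable $\lambda$, choose a continuous chain $\langle\A_\alpha:\alpha<\lambda\rangle$ with $N,N',g\in\A_0$, $\alpha\subseteq\A_\alpha\in\A_{\alpha+1}$ and $|\A_\alpha|=|\alpha|+\aleph_0$. Put $N_\alpha=N\cap\A_\alpha$ and $N'_\alpha=N'\cap\A_\alpha$. We build an increasing chain of isomorphisms $f_\alpha:N_\alpha\to N'_\alpha$ that agree with $g$.

The countable case gives $f_0$, and at limits we take unions. By Lemma~\ref{hered}, $(N_{\alpha+1},N_\alpha)$ and $(N'_{\alpha+1},N'_\alpha)$ are saturated members of $\K_{j+1}$ of the same size, which is less than $\lambda$. The map $f_\alpha$ and the restriction of $g$ together form an isomorphism between their boundaries $\partial_{J\cup\{j\}}$. By induction this extends to $f_{\alpha+1}$. \ep

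\section{The proof of Theorem~\ref{main}}

\subsection{Stability from categoricity}

For an ordinal $\theta$, regard $\theta\times Q_n$ as an $n$-order, ordered lexicographically and colored by the second coordinate. The next Lemma is a standard pressing-down argument.

\begin{Lemma}\label{cohere}
Let $N\preceq\Phi_n(\theta\times Q_n)$ be the union of a continuous chain $\langle M_\delta:\delta<\omega_1\rangle$ of countable models, and let $\abar_\delta$ be tuples from $N$. Then $\tp(\abar_\gamma/M_\gamma)=\tp(\abar_\delta/M_\gamma)$ for some $\gamma<\delta$.
\end{Lemma}

\bp Fix a support for each element of $N$. Let $X_\delta$ be the set of first coordinates occurring in supports of elements of $M_\delta$. For each $\delta$, record the terms of $\abar_\delta$ and the quantifier-free type of its support. For each point $(\xi,q)$ of that support, also record $q$, whether $\xi\in X_\delta$, and the least element of $X_\delta$ that is at least $\xi$, if there is one.

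By Fodor's lemma, two limit ordinals $\gamma<\delta$ have the same record. The supports of $\abar_\gamma$ and $\abar_\delta$ then have the same quantifier-free type over $X_\gamma\times Q_n$. \ep

\begin{Proposition}\label{embed}
Suppose $(*)_n$ holds and $\At_T$ is categorical in $\theta=\aleph_{n+1}$. Let $j\le n$. If a member of $\K_j$ has size $\aleph_{n+1-j}$, and its sides are all saturated of that size, then it embeds elementarily in $\Phi_j(\theta\times Q_j)$.
\end{Proposition}

\bp We argue by induction on $j$. For $j=0$ this is categoricity. Assume it for some $j<n$, put $m=n-j$, and let $(N',N)\in\K_{j+1}$ have size $\aleph_m$, with saturated sides of size $\aleph_m$.

By Proposition~\ref{unique}, $N$ is the only saturated member of $\K_j$ of size $\aleph_m$. So we can build a continuous chain $\langle N_\alpha:\alpha<\omega_{m+1}\rangle$ with $(N_{\alpha+1},N_\alpha)\cong(N',N)$ for all $\alpha$. At limit stages, Lemma~\ref{sat}(1) shows that the union is again isomorphic to $N$. Let $N^*$ be the union of the whole chain.

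Each side of $N_{\alpha+1}$, paired with the corresponding side of $N_\alpha$, is a side of $(N_{\alpha+1},N_\alpha)$. It thus belongs to $\K_j$, and so is a rich pair. Hence the sides of $N^*$ are saturated of size $\aleph_{m+1}$. By induction we may assume $N^*\preceq\Phi_j(\theta\times Q_j)$.

Choose $\A$ of size $\aleph_m$, containing all this data, with $\delta=\A\cap\omega_{m+1}$ an ordinal. Put $X=\A\cap\theta$ and $B=\Phi_j(X\times Q_j)$. Then $N^*\cap\A=N_\delta\preceq B\subseteq\A$. The type over $N^*$ of a tuple from $B$ has a base in $\A$, by elementarity. So $B\ind_{N_\delta}N^*$, and by symmetry
$$N_{\delta+1}\ind_{N_\delta}B.$$

Let $I=\theta\times Q_{j+1}$ and let $I_2$ be its last predicate. Embed $\theta\times Q_j$ in $I$ as a $j$-order, one copy of $Q_j$ at a time. Send the copies indexed by $X$ into $I_2$, and send the others into the complement of $I_2$. Call the image $I_1$, and identify it with $\theta\times Q_j$. Then $I_1\cap I_2=X\times Q_j$, so Lemma~\ref{EMind} gives $N_{\delta+1}\ind_B\Phi_j(I_2)$. By (T1), $N_{\delta+1}\ind_{N_\delta}\Phi_j(I_2)$. By Lemma~\ref{pairs}(2), $(N_{\delta+1},N_\delta)\preceq\Phi_{j+1}(I)$, as required. \ep

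\begin{Proposition}\label{stable}
If $(*)_n$ holds and $\At_T$ is categorical in $\aleph_{n+1}$, then $\K_n$ is $\aleph_0$-stable.
\end{Proposition}

\bp Suppose not, and let $M\in\K_n$ be countable. Call a countable extension $M'$ of $M$ {\em ample} if $(M',M^*)\in\K_{n+1}$ for some $M^*\succeq M$. Every countable extension of $M$ lies in an ample one. If $M'$ is ample over $M$, then by $(*)_n$ and Lemma~\ref{rich}(2), each side of $M'$ is rich over the corresponding side of $M$.

We find a continuous chain $\langle M_\delta:\delta<\omega_1\rangle$ of ample extensions, with tuples $\abar_\delta$ from $M_{\delta+1}$, such that $\tp(\abar_\gamma/M_\gamma)\ne\tp(\abar_\delta/M_\gamma)$ whenever $\gamma<\delta$. There are two cases.

\medskip\noindent{\bf Case 1.} Some type in $S(M)$ is unconstrained. Realize it in an ample extension $M'$ and apply Proposition~\ref{antichain}.

\medskip\noindent{\bf Case 2.} Every type in $S(M)$ is constrained. Choose distinct $p_\delta\in S(M)$ for $\delta<\omega_1$. Put $M_0=M$, and let $M_{\delta+1}$ be an ample extension of $M_\delta$ containing a realization $\abar_\delta$ of $p_\delta|M_\delta$.

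\medskip In either case the union of the chain has size $\aleph_1$, and its sides are saturated of size $\aleph_1$. By Proposition~\ref{embed}, it embeds in $\Phi_n(\omega_{n+1}\times Q_n)$. This contradicts Lemma~\ref{cohere}. \ep

\subsection{Conclusion}

We need one more standard observation. Suppose $\At_T$ is $\aleph_0$-stable, and consider the condition:
\begin{quote}
$(\dagger)$\quad Whenever $M\preceq N$ with $M$ countable and $|N|=\aleph_1$, $N$ realizes every type in $S(M)$.
\end{quote}
There is a saturated model of size $\aleph_1$, so $\aleph_1$-categoricity implies $(\dagger)$.

Moreover, $(\dagger)$ implies that every model is saturated. To see this, suppose $N$ omits a type over $M$, where $|M|<|N|$. By counting schemes, this is an $L_{\omega_1,\omega}$ property of the pair $(N,M)$. Keisler's two-cardinal theorem \cite{Ke71} says that a sentence of $L_{\omega_1,\omega}$ with a model $(N,M)$ satisfying $\aleph_0\le|M|<|N|$ has one with $|M|=\aleph_0$ and $|N|=\aleph_1$. This contradicts $(\dagger)$.

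\medskip\noindent{\bf Proof of Theorem~\ref{levels}.}\quad
Consider these three statements:
\begin{itemize}
\item[(i)] $\At_T$ is categorical in $\aleph_1,\dots,\aleph_n$;
\item[(ii)] $\At_T$ is $\aleph_1$-categorical and $\K^{(0)},\dots,\K^{(n-1)}$ are $\aleph_0$-stable;
\item[(iii)] $(*)_n$ and $(\dagger)$ hold.
\end{itemize}
Note that $(*)_0$ is vacuous, and that $(*)_j$ implies $\K_j=\K^{(j)}$. So (ii) implies (iii), by repeated use of Proposition~\ref{step}. Likewise (i) implies (iii), by using Propositions~\ref{stable} and~\ref{step} alternately. If (iii) holds, then all members of $\At_T$ are saturated, and Proposition~\ref{unique} with $j=0$ gives (i). Then (ii) follows as well. \ep

\noindent{\bf Proof of Theorem~\ref{main}, $(1)\Leftrightarrow(2)$.}\quad
Under (1), we have just seen that $(\dagger)$ and all the $(*)_n$ hold. So every model is saturated, and Proposition~\ref{unique} gives categoricity in every uncountable cardinal. The converse is trivial. \ep

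\noindent{\bf Proof of Corollary~\ref{cor}.}\quad
(1) Having arbitrarily large models is equivalent to the existence of a template $\Phi$. This is a $\Sigma^1_1$ statement, so we may take $\Phi\in L[T]$. It then suffices to see that (iii) is absolute.

The orbits of the countable structures $\Phi_j(Q_j)$ are absolute. Stability of $\K_j$ says that certain Polish spaces have no perfect subset, and richness of a given countable pair is $\Pi^1_1$. So $(*)_n$ is absolute. Condition $(\dagger)$ says that a certain sentence of $L_{\omega_1,\omega}(Q)$ has no model. This is absolute by Keisler's completeness theorem \cite{Ke70}.

The second assertion follows from the first and from $(1)\Leftrightarrow(2)$ of Theorem~\ref{main}.

(2) Let $\psi$ be such a sentence, and take a template $\Psi$ whose models satisfy $\psi$. The model of $\psi$ of size $\aleph_1$ is $\Psi(I)$ for a dense order $I$ without endpoints. So it satisfies the Scott sentence $\varphi$ of $\Psi({\mathbb Q})$. By L\"owenheim--Skolem, every uncountable model of $\psi$ satisfies $\varphi$, and conversely $\varphi$ implies $\psi$. Now apply $(1)\Rightarrow(2)$ of Theorem~\ref{main} to the atomic class of models of $\varphi$. \ep

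It remains to bring in excellence. We use the following results, of which the first two are from \cite{Sh87} (see also \cite{Ba09}) and the third is from \cite{Ba12}.

\begin{Fact}\label{shelah}
\begin{enumerate}
\item An excellent class that is categorical in one uncountable cardinal is categorical in all of them.
\item If $2^{\aleph_n}<2^{\aleph_{n+1}}$ for all $n$, then an atomic class that is categorical in every $\aleph_n$ is excellent.
\item Excellence is absolute.
\end{enumerate}
\end{Fact}

\noindent{\bf Proof of Theorem~\ref{main}, $(2)\Leftrightarrow(3)$.}\quad
That (3) implies (2) is Fact~\ref{shelah}(1). Assume (2). By Corollary~\ref{cor}(1), it also holds in $L[T]$, which satisfies GCH. So $\At_T$ is excellent in $L[T]$ by Fact~\ref{shelah}(2), and hence in $V$ by Fact~\ref{shelah}(3). \ep

\end{document}
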